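\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Poly}{\mathcal{P}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title{Breakpoints of Complementarity Paths and the\\ Smoothed Complexity of Lemke's Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lemke's algorithm is the classical pivoting method for convex quadratic programs and monotone linear complementarity problems. On linear programs it is Dantzig's self-dual simplex method. It takes exponentially many pivots in the worst case. We prove that its smoothed complexity is polynomial for all three problem classes. With $N$ complementary pairs and Gaussian noise of standard deviation $\sigma$, the textbook algorithm takes $\widetilde O(N^{5/4}\sigma^{-1})$ pivots in expectation, and $\widetilde O(N^{5/4}\sigma^{-1/2})$ if its covering vector is chosen at random. Both exponents of $\sigma$ are optimal. No feasibility, boundedness or strong convexity is assumed. The proof rests on an inequality between minors of a monotone matrix, which charges the breakpoints of a complementarity path to two quantities that are monotone along it. The same method applies when the matrix is left unperturbed. In particular, it bounds the smoothed number of breakpoints of the projections curve of a polytope.
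\end{abstract}

\section{Introduction}

Consider the problem of minimizing a convex quadratic function over a polyhedron $\Poly$. Linear programming, Euclidean projection, Lasso regression and support vector machines are all of this form. The optimality conditions are a \emph{linear complementarity problem} $\mathrm{LCP}(M,q)$: find $z,s\in\R^N_+$ with $s=Mz+q$ and $z^\top s=0$. Convexity makes the matrix $M$ \emph{monotone}, meaning that $z^\top Mz\ge0$ for all $z$. It need not be symmetric.

Many exact methods for these problems move $q$ along a line and follow the solution. That is, they trace the piecewise linear \emph{complementarity path}
\begin{equation}\label{eq:path}
\Gamma\coloneqq\{(z,s,\lambda)\in\R^N_+\times\R^N_+\times\R:\ s=Mz+q+\lambda d,\ z^\top s=0\},
\end{equation}
and pay one pivot at each breakpoint. Lemke's algorithm \cite{Lemke} takes a positive \emph{covering vector} $d$, traditionally $d=\one$. It starts at a large $\lambda$, where $z=0$ is a solution, and decreases $\lambda$ to zero. Other choices of $d$ give parametric quadratic programming, regularization paths, and the projections curve $g(\lambda)=\Pi_\Poly(x_0-\lambda w)$, where $\Pi_\Poly$ is the Euclidean projection onto $\Poly$.

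\subsection{Key Open Question}

Gupta, Mortagy and Pokutta \cite{GMP} designed descent methods whose running time is governed by the number of breakpoints of the projections curve, in place of geometric constants such as the pyramidal width. They bounded this number by $O(2^m)$ for a polytope with $m$ facets, and conjectured that it is polynomial in $m$. In the worst case the conjecture fails, as can be read off from the Lasso paths of Mairal and Yu \cite{MY} (see Remark~\ref{rem:MY}). Lemke's algorithm is also exponential in the worst case, even for monotone $M$ \cite{Murty}.

The question that remains is whether long paths are fragile. \emph{Does a small random perturbation of the data make a monotone complementarity path short? In particular, does Lemke's algorithm have polynomial smoothed complexity?}

Spielman and Teng \cite{ST} proved such a result for a two-phase shadow-vertex simplex method. Their proof and its successors count the vertices of a planar projection of a polyhedron. Along Lemke's path the feasible region and the objective move together, and for a quadratic objective the iterates need not be vertices. To our knowledge, no polynomial smoothed bound was known for Lemke's algorithm, even on linear programs. We prove one here.

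\subsection{Contributions}

Our results fall into three groups.

\begin{enumerate}
\item[(1.)] \textbf{Structure of the Path (Section~\ref{sec:structure}):} The parameter $\lambda$ and the quantity $\nu=d^\top z$ are both monotone along $\Gamma$. The expected variation of each is an integral of principal minors, whereas the expected number of breakpoints is an integral of non-principal minors. We compare the two kinds of minors in Lemma~\ref{lem:minors}. The resulting bound (Theorem~\ref{thm:count}) says, informally, that pair $i$ produces about
\[
\sqrt{\frac{(\text{range of }\lambda)\cdot(\text{range of }\nu)}{(\text{noise in }s_i)\cdot(\text{noise in }z_i)}}
\]
breakpoints at most. No condition number appears.

\item[(2.)] \textbf{Smoothed Complexity (Section~\ref{sec:lemke}):} Our main result is Theorem~\ref{thm:main}. It covers linear programs, convex quadratic programs with a Hessian of any rank, and general monotone LCPs.
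\begin{enumerate}
\item \textbf{Textbook algorithm:} With $d=\one$, the expected number of pivots is $\widetilde O(N^{5/4}\sigma^{-1})$. This counts the entire run, including the detection of infeasibility or unboundedness.
\item \textbf{Random covering vector:} With $d$ drawn at random from $[1,2]^N$, the bound improves to $\widetilde O(N^{5/4}\sigma^{-1/2})$.
\end{enumerate}

\item[(3.)] \textbf{Unperturbed Matrices and Lower Bounds (Sections~\ref{sec:fixed} and \ref{sec:lower}):}
\begin{enumerate}
\item \textbf{Noise in $q$ only:} For an arbitrary monotone $M$ we obtain bounds that grow with the square root of the size of the solution (Theorem~\ref{thm:fixed}). This model preserves sparsity. It gives a smoothed form of the conjecture of \cite{GMP} for bounded step sizes, which is the range their algorithms use (Corollary~\ref{cor:proj}).
\item \textbf{Tightness:} Both exponents of $\sigma$ in (2.) are optimal, already for linear programs (Theorem~\ref{thm:lower}).
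\end{enumerate}
\end{enumerate}

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|}
\hline
\textbf{Algorithm} & \textbf{Problems} & \textbf{Expected pivots}\\ \hline
Two-phase shadow vertex \cite{BH} & LP & $O(n^{11/4}\sigma^{-1/2}\log^{7/4}m)$\\ \hline
\textsc{Lemke}, $d=\one$ & LP, convex QP, monotone LCP & $O(N^{5/4}\sigma^{-1}\log^{1/2}(1/\sigma))$\\ \hline
\textsc{Lemke}, random $d$ & LP, convex QP, monotone LCP & $O(N^{5/4}\sigma^{-1/2}\log(1/\sigma))$\\ \hline
\end{tabular}
\caption{Smoothed bounds. A program with $n$ variables and $m$ constraints has $N=n+m$. The last two rows are Theorem~\ref{thm:main}. The perturbation models are compared in Section~\ref{sec:related}.}
\label{tab:bounds}
\end{table}

\paragraph{Outline.} Sections~\ref{sec:related} and \ref{sec:prelim} contain related work and preliminaries. Section~\ref{sec:structure} proves the counting theorem, and Section~\ref{sec:lemke} applies it to Lemke's algorithm. Section~\ref{sec:fixed} treats unperturbed matrices and the projections curve, and Section~\ref{sec:lower} gives the lower bounds. One tail estimate is proved in Appendix~\ref{app:tail}.

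\section{Related Work}\label{sec:related}

Exponentially long paths are known for Lemke's algorithm \cite{Murty}, for support vector machines \cite{GJM} and for the Lasso \cite{MY}. Disser and Mosis \cite{DM} recently gave an exponential example for Wolfe's minimum-norm-point method with its original insertion rule.

The probabilistic study of Lemke's algorithm on linear programs goes back to Smale \cite{Smale}, who considered spherically symmetric data. Adler and Megiddo \cite{AM} and Todd \cite{Todd} proved quadratic average-case bounds for a lexicographic covering vector. These analyses use symmetries of the distribution, such as invariance under sign changes, which a small perturbation of a fixed instance does not have. Megiddo \cite{Megiddo} showed that for spherically symmetric, non-monotone data and $d=\one$, the expected number of crossings between complementary cones is exponential. Some structural hypothesis on $M$ is therefore needed. Writing such counts as integrals over complementary cones, as we do in Lemma~\ref{lem:integrals}, follows this literature.

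The smoothed bound of Spielman and Teng \cite{ST} was improved in a series of works, including \cite{Vershynin,DH,HLZ}. The best bound we know of is that of Bach and Huiberts \cite{BH}, shown in Table~\ref{tab:bounds}. Their model has free variables and an unperturbed objective, and normalizes only the rows of the constraint matrix. Ours has unperturbed sign constraints and a perturbed objective, and also normalizes the columns. If only the rows of a linear program are normalized, we can divide the data by $\sqrt m$, and our second bound becomes $\widetilde O(N^{3/2}\sigma^{-1/2})$. Our dependence on the dimension is thus better when $m=O(n)$, and theirs is better when $m$ is much larger than $n$. Kelner and Spielman \cite{KS} and Bach, Black, Huiberts and Kafer \cite{BBHK} analyze shadow-vertex methods with a perturbed right-hand side and an unperturbed matrix. For quadratic objectives, the closest result is that of Li and Singer \cite{LS}. They bound the Lasso path with high probability, for a perturbed design of full column rank.

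We borrow three ideas from these works. Comparing a density at nearby configurations is central to \cite{ST,DH}. A random auxiliary direction is used in \cite{KS}, and is the source of the exponent $1/2$ in \cite{BH}. Our lower bound uses repeated folding in the style of Ben-Tal and Nemirovski \cite{BN}, which was applied to smoothed shadows in \cite{HLZ}.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean and spectral norms, $e_i$ for the $i$th unit vector, $M_i$ for the $i$th column of $M$, and $M_{TS}$ for the submatrix with rows $T$ and columns $S$. Constants in $O(\cdot)$ are absolute. The real eigenvalues of a monotone matrix are nonnegative, and hence so is its determinant.

\paragraph{Smoothed instances.} We consider two models. In the \emph{QP model}, the program
\[
\min\ \tfrac12\|Bx\|^2+c^\top x\quad\text{s.t.}\quad Ax\ge b,\ x\ge0
\]
has $A\in\R^{m\times n}$ and $B\in\R^{k\times n}$, where $m,n\ge1$ and $0\le k\le n$. The case $k=0$ is linear programming. With multipliers $y$, its optimality conditions are the LCP of size $N=n+m$ given by
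\[
z=\begin{pmatrix}x\\y\end{pmatrix},\qquad M=\begin{pmatrix}B^\top B&-A^\top\\A&0\end{pmatrix},\qquad q=\begin{pmatrix}c\\-b\end{pmatrix}.
\]
We call the index sets of $x$ and of $y$ the two \emph{blocks}. In the \emph{LCP model}, $M=B^\top B+A-A^\top$ with $A,B\in\R^{N\times N}$ and $N\ge2$. Every monotone matrix can be written in this way.

In either model, an instance is \emph{$\sigma$-smoothed} if the entries of $A,B,q$ are independent Gaussians with standard deviation $\sigma\in(0,N^{-1/2}]$. Their means $\bar A,\bar B,\bar q$ are arbitrary, subject to the normalization
\[
\|\bar B\|\le1,\qquad\|\bar q\|_\infty\le1,\qquad\text{every row and column of $\bar A$ has norm at most }1.
\]
The Hessian is perturbed through its factor $B$ so that the problem stays convex. A standard Gaussian matrix $G$ with at most $N$ rows and columns has $\E\|G\|^4=O(N^2)$. Therefore
\begin{equation}\label{eq:moments}
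\E\|B\|^4=O(1),\qquad\E\|M_i\|^2=O(1),\qquad\E\|q\|_\infty=O(1).
\end{equation}

\paragraph{Directions.} A \emph{fixed direction} is a deterministic $d$ with $\|d\|_\infty\le1$. A \emph{random covering vector} has independent entries with density $\rho(t)=2\sin^2(\pi t)$ on $[1,2]$, and is independent of the data. The density $\rho$ vanishes at both endpoints, and the scores $\psi_j\coloneqq\rho'(d_j)/\rho(d_j)$ have mean $0$ and variance $4\pi^2$. To treat both cases together, put
\[
(\tau,\bar d)\coloneqq(0,d)\ \text{ for a fixed direction},\qquad(\tau,\bar d)\coloneqq(1,\one)\ \text{ for a random covering vector}.
\]

\begin{algorithm}[t]
\caption{\textsc{Lemke}}\label{alg:lemke}
\begin{algorithmic}[1]
\Require Monotone $M$, vector $q$, covering vector $d>0$.
\State If $q\ge0$, return $z=0$.
\State In the system $s=Mz+q+\lambda d$, pivot $\lambda$ into the basis in place of an $s_i$ minimizing $q_i/d_i$.
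\While{$\lambda$ is basic}
\State Increase the complement of the variable that has just left the basis.
\State If no basic variable blocks the increase, report that there is no solution.
\State Otherwise, pivot out the first basic variable that reaches zero.
\EndWhile
\State \Return $z$
\end{algorithmic}
\end{algorithm}

A \emph{breakpoint} of $\Gamma$ is a point of $\Gamma$ with $z_i=s_i=0$ for some $i$. We use the following classical facts about Algorithm~\ref{alg:lemke}. Their nondegeneracy hypothesis holds almost surely when $q$ is Gaussian and independent of $(M,d)$.

\begin{theorem}[Lemke \cite{Lemke}; see {\cite[Section 4.4]{CPS}}]\label{thm:classical}
Let $M$ be monotone and $d>0$. Suppose that $q$ is not in the span of fewer than $N$ columns of $[I,-M,-d]$. Then \textsc{Lemke} terminates, and it returns a solution of $\mathrm{LCP}(M,q)$ whenever one exists. It moves along $\Gamma$, and each pivot except possibly the last arrives at a new breakpoint with $\lambda>0$.
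\end{theorem}

\section{Structure of the Complementarity Path}\label{sec:structure}

In this section $(M,d)$ is any random pair such that $M$ is monotone and all entries have finite moments of every order. We take $q=\bar q+\sigma\gamma$, where $\gamma$ is a standard Gaussian vector. All other randomness is denoted by $\omega$ and is independent of $\gamma$. Let $\varphi$ be the density of $q$, so that $\nabla\varphi=-\sigma^{-1}\gamma\varphi$. Recall that $\nu=d^\top z$.

\subsection{Pieces and Breakpoints}

A point $\xi=(z,s,\lambda)$ satisfies the linear equation in \eqref{eq:path} exactly when $q$ equals $q_\xi\coloneqq s-Mz-\lambda d$. For a random variable $X=X(\omega,q)$, define a deterministic function of $\xi$ by
\[
\av X(\xi)\coloneqq\E_\omega\big[X(\omega,q_\xi)\,\varphi(q_\xi)\big].
\]
For $S\subseteq[N]$, let
\[
C_S\coloneqq\{\xi:\ z,s\ge0,\ \ z_j=0\text{ for }j\notin S,\ \ s_j=0\text{ for }j\in S\},\qquad\Gamma_S\coloneqq\Gamma\cap C_S.
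\]
We identify $C_S$ with $\R_+^N\times\R$ through its free coordinates. Whenever an index $i\notin S$ is given, we write $T\coloneqq S\cup\{i\}$ and $C_{S,i}\coloneqq C_S\cap C_T$. Every breakpoint lies in some $C_{S,i}$. Three minors will be needed:
\[
D_S\coloneqq\det M_{SS},\qquad
\widehat D_S\coloneqq\det\begin{pmatrix}M_{SS}&d_S\\-d_S^\top&0\end{pmatrix}=d_S^\top\adj(M_{SS})\,d_S,\qquad
J_{S,i}\coloneqq\big|\det[\,M_{TS}\ \ d_T\,]\big|.
\]
Here $D_\emptyset=1$ and $\widehat D_\emptyset=0$. The first two are determinants of monotone matrices, so they are nonnegative. Put $F_S\coloneqq D_S+\widehat D_S$.

\begin{lemma}[Integral formulas]\label{lem:integrals}
Almost surely, each $\Gamma_S$ is a convex subset of a line and there are at most $N2^N$ breakpoints. For a random variable $H\ge0$, a Borel function $f(\xi)\ge0$ and a Borel set $\Omega$,
\begin{gather*}
\E\Big[H\int_{\Gamma_S}f\,|\dd\lambda|\Big]=\int_{C_S}f\,\av{HD_S},\qquad
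\E\Big[H\int_{\Gamma_S}f\,|\dd\nu|\Big]=\int_{C_S}f\,\av{H\widehat D_S},\\
\E\,\big|\Gamma\cap C_{S,i}\cap\Omega\big|=\int_{C_{S,i}\cap\Omega}\av{J_{S,i}}.
\end{gather*}
\end{lemma}

\begin{proof}
Fix $\omega$. The spans of $C_S$ and $C_{S,i}$ have dimensions $N+1$ and $N$. On either span, if the linear map $\xi\mapsto q_\xi$ is not onto $\R^N$, then its fiber over $q$ is almost surely empty. Otherwise the fiber is a line or a point, respectively. This proves the first claim.

The maps $\xi\mapsto(q_\xi,\lambda)$ and $\xi\mapsto(q_\xi,\nu)$ on the span of $C_S$ have absolute determinants $D_S$ and $\widehat D_S$. The map $\xi\mapsto q_\xi$ on the span of $C_{S,i}$ has absolute determinant $J_{S,i}$. When the relevant determinant is nonzero, the formula conditional on $\omega$ is a linear change of variables. When it is zero, both sides vanish: either the fiber is almost surely empty, or the coordinate in question is constant on it. Now average over $\omega$.
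\end{proof}

We write $\int_\Gamma$ for $\sum_S\int_{\Gamma_S}$. The next lemma says that the path sweeps through each value of $\lambda$, and each value of $\nu$, at most once.

\begin{lemma}[Monotonicity]\label{lem:mono}
The level sets of $\lambda$ and of $\nu$ on $\Gamma$ are convex. Almost surely, every Borel function $f\ge0$ satisfies
\[
\int_\Gamma f\,|\dd\lambda|\le\int_\R\ \sup_{\Gamma\cap\{\lambda=t\}}f\ \dd t,
\qquad
\int_\Gamma f\,|\dd\nu|\le\int_\R\ \sup_{\Gamma\cap\{\nu=t\}}f\ \dd t,
\]
where $\sup\emptyset=0$.
\end{lemma}

\begin{proof}
Any two points of $\Gamma$ satisfy
\[
-z^\top s'-z'^\top s=(z-z')^\top(s-s')\ge(\lambda-\lambda')(\nu-\nu').
\]
If $\lambda=\lambda'$ or $\nu=\nu'$, then $z^\top s'=z'^\top s=0$, and so the segment between the two points lies in $\Gamma$.

All but finitely many levels contain no breakpoint. Suppose such a level meets, at a point $\xi$, a piece $\Gamma_S$ on which the coordinate is not constant. At $\xi$ we have $z_j>0$ for $j\in S$ and $s_j>0$ for $j\notin S$, so a neighborhood of $\xi$ meets no other piece. Thus $\xi$ is isolated in its level set. By convexity it is the only point of that set, and both inequalities follow.
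\end{proof}

\subsection{An Inequality Between Minors}

We now bound the weight of a breakpoint by the weights of the two pieces that meet there.

\begin{lemma}[Minor inequality]\label{lem:minors}
For $i\notin S$, we have $J_{S,i}\le\big(D_S\widehat D_T\big)^{1/2}+\big(\widehat D_SD_T\big)^{1/2}$.
\end{lemma}

\begin{proof}
Up to sign, all five quantities are minors of the monotone matrix
\[
X=\begin{pmatrix}M_{TT}&d_T\\-d_T^\top&0\end{pmatrix}.
\]
By continuity, it suffices to prove the inequality for the corresponding minors of $X+\epsilon I$ with $\epsilon>0$. For this matrix $D_S>0$. Let $\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$ be the Schur complement of its $S$ block. The Schur complement is monotone, as one sees by choosing the $S$ coordinates of a test vector so that the $S$ rows of the product vanish. Hence $a,e\ge0$ and $|b+c|\le2\sqrt{ae}$. It follows that
\[
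ae-bc=ae+b^2-b(b+c)\ge\big(|b|-\sqrt{ae}\big)^2,
\]
so $|b|\le\sqrt{ae-bc}+\sqrt{ae}$. Multiply by $D_S$ and use
\[
J_{S,i}=|b|D_S,\qquad D_T=aD_S,\qquad\widehat D_S=eD_S,\qquad\widehat D_T=(ae-bc)D_S.\qedhere
\]
\end{proof}

\subsection{Number of Breakpoints}

From a point $\xi\in C_{S,i}$ one can enter $C_S$ by increasing $s_i$, or enter $C_T$ by increasing $z_i$. The \emph{$s$-arm of length $\ell$} at $\xi$ is the segment on which $s_i$ runs over $[0,\ell]$ and all other coordinates of $\xi$ are fixed. The \emph{$z$-arm of length $r$} is defined likewise. Breakpoints are rare when the weights vary slowly along long arms.

\begin{theorem}[Counting theorem]\label{thm:count}
Fix $i\in[N]$, a Borel set $\Omega$, Borel functions $f_1,f_2\ge0$ of $\xi$, and a random variable $H\ge1$. Suppose that for each $S\not\ni i$, every $\xi\in C_{S,i}\cap\Omega$ has arms of lengths $\ell,r>0$ with the following properties.
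\begin{enumerate}
\item[(i)] For both $W=D$ and $W=F$,
\[
\ell\,|\partial_{s_i}\av{W_S}|\le\av{HW_S}\ \text{ on the $s$-arm},\qquad
r\,|\partial_{z_i}\av{W_T}|\le\av{HW_T}\ \text{ on the $z$-arm}.
\]
\item[(ii)] $\ell r\,f_1(\xi')f_2(\xi'')\ge1$ for all $\xi',\xi''$ in the union of the two arms.
\end{enumerate}
Then the expected number of points of $\Gamma\cap\Omega$ with $z_i=s_i=0$ is at most
\[
2\,\Big(\E\Big[H\int_\Gamma f_1\,|\dd\lambda|\Big]\cdot\E\Big[H\int_\Gamma f_2\,\big(|\dd\lambda|+|\dd\nu|\big)\Big]\Big)^{1/2}.
\]
\end{theorem}

\begin{proof}
Fix $S$ and $\xi$. A continuously differentiable function $h$ satisfies $\ell h(0)\le\int_0^\ell(h+\ell|h'|)$. Together with (i) and $H\ge1$, this gives
\begin{equation}\label{eq:trace}
\ell\,\av{W_S}(\xi)\le2\int_{s\text{-arm}}\av{HW_S},\qquad r\,\av{W_T}(\xi)\le2\int_{z\text{-arm}}\av{HW_T}.
\end{equation}
Let $a_1,a_2$ be the infima of $f_1,f_2$ over the two arms, so that $\ell ra_1a_2\ge1$. By Lemma~\ref{lem:minors}, the bound $\widehat D\le F$, and the Cauchy--Schwarz inequality in $\omega$, at the point $\xi$ we have
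\begin{align*}
\av{J_{S,i}}
&\le\sqrt{\ell a_1\av{D_S}\cdot ra_2\av{F_T}}+\sqrt{ra_1\av{D_T}\cdot\ell a_2\av{F_S}}\\
&\le\sqrt{a_1\big(\ell\av{D_S}+r\av{D_T}\big)\cdot a_2\big(\ell\av{F_S}+r\av{F_T}\big)}
\ \le\ 2\sqrt{U_1(\xi)U_2(\xi)}.
\end{align*}
The last step is \eqref{eq:trace}, where
\[
U_1(\xi)\coloneqq\int_0^\infty f_1\av{HD_S}\,\dd s_i+\int_0^\infty f_1\av{HD_T}\,\dd z_i
\]
integrates over the two full rays from $\xi$, and $U_2$ is defined in the same way with $f_2$ and $F$.

Integrate over $\xi\in C_{S,i}\cap\Omega$, sum over $S\not\ni i$, and apply Cauchy--Schwarz again. By Lemma~\ref{lem:integrals}, the expected count is at most
\[
2\Big(\sum_{S\not\ni i}\int_{C_{S,i}}U_1\Big)^{1/2}\Big(\sum_{S\not\ni i}\int_{C_{S,i}}U_2\Big)^{1/2}.
\]
The rays from $C_{S,i}$ sweep out $C_S$ and $C_T$, and each subset of $[N]$ occurs exactly once as an $S$ or a $T$. By Lemma~\ref{lem:integrals}, the two sums are the two expectations in the statement.
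\end{proof}

\section{Smoothed Complexity of Algorithm \textsc{Lemke}}\label{sec:lemke}

\begin{theorem}[Main theorem]\label{thm:main}
Consider a $\sigma$-smoothed instance in the QP model or the LCP model.
\begin{enumerate}
\item[(a)] With $d=\one$, the expected number of pivots of \textsc{Lemke} is
\[
O\big(N^{5/4}\sigma^{-1}\sqrt{\log(1/\sigma)}\big).
\]
For any fixed direction $d$, the same bound holds for the expected number of breakpoints of $\Gamma$ with $\lambda\in[0,4]$.
\item[(b)] With a random covering vector, the expected number of pivots of \textsc{Lemke} is
\[
O\big(N^{5/4}\sigma^{-1/2}\log(1/\sigma)\big).
\]
\end{enumerate}
\end{theorem}

The proof supplies the arms required by Theorem~\ref{thm:count}. The noise in $q$ and $d$ gives arms of length $\sigma+\tau\lambda$ (Lemma~\ref{lem:vector}). This alone is not enough, because the range of $\nu$ is unbounded. The noise in $M$ lengthens one of the two arms in proportion to $|\nu|$ (Lemma~\ref{lem:matrix}), and the range of $\nu$ then enters only logarithmically.

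\subsection{Noise in the Vectors}

\begin{lemma}\label{lem:vector}
In the setting of Section~\ref{sec:structure}, let $d$ be a fixed direction or a random covering vector. Fix $i$, and set
\[
H_0\coloneqq1+|\gamma_i|+|\gamma^\top M_i|+\tau\big(|\psi_i|+|\psi^\top M_i|+M_{ii}\big).
\]
Then $\E H_0^2=O(1+\E\|M_i\|^2)$. For $S\not\ni i$, $W\in\{D,F\}$ and $\lambda\ge0$,
\[
(\sigma+\tau\lambda)\,|\partial_{s_i}\av{W_S}|\le\av{H_0W_S},\qquad(\sigma+\tau\lambda)\,|\partial_{z_i}\av{W_T}|\le\av{H_0W_T}.
\]
\end{lemma}

\begin{proof}
The vectors $\gamma$ and $\psi$ are independent of $M$ and have independent centered entries of bounded variance. This gives the moment bound. Differentiating $\varphi(q_\xi)$ gives
\begin{equation}\label{eq:deriv}
\sigma\,\partial_{s_i}\av{W_S}=-\av{\gamma_iW_S},\qquad\sigma\,\partial_{z_i}\av{W_T}=\av{(\gamma^\top M_i)W_T},
\end{equation}
which settles the case $\tau=0$.

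Let $\tau=1$. For a vector $h$ that does not depend on $d$, let $\partial_h$ denote the derivative with respect to $d$ in direction $h$. Integration by parts in $d$ yields
\[
\lambda\sigma^{-1}\av{(\gamma^\top h)W}=-\av{(\psi^\top h)W}-\av{\partial_hW}.
\]
First take $h=e_i$. Since $W_S$ does not involve $d_i$, we get $\lambda|\partial_{s_i}\av{W_S}|\le\av{|\psi_i|W_S}$.

Next take $h=M_i$. Then $\partial_hD_T=0$. The minor $\widehat D_T$ is a nonnegative quadratic form in $d$, whose value at $h$ is $h_T^\top\adj(M_{TT})h_T=M_{ii}D_T$. Hence $|\partial_h\widehat D_T|\le\widehat D_T+M_{ii}D_T$, and so
\[
\lambda\,|\partial_{z_i}\av{W_T}|\le\av{(|\psi^\top M_i|+1+M_{ii})W_T}.
\]
Adding these two bounds to those from \eqref{eq:deriv} completes the proof.
\end{proof}

\subsection{Noise in the Matrix}

Fix $i$ and split $d=u+v$ as follows. In the QP model, $u$ is the part of $d$ supported on the block containing $i$, and $v$ is the part on the other block. In the LCP model, $u=0$ and $v=d$. Split $\bar d=\bar u+\bar v$ in the same way. For $z\ge0$ we then have $|u^\top z|\ge|\bar u^\top z|$ and $|v^\top z|\ge|\bar v^\top z|$.

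\begin{lemma}\label{lem:matrix}
For a $\sigma$-smoothed instance, there is a random variable $H_1\ge0$ with $\E H_1^2=O(1)$ such that, for $S\not\ni i$, $W\in\{D,F\}$ and $\lambda\in[0,4]$,
\[
\frac{\sigma|\bar v^\top z|}{\sqrt N}\,|\partial_{s_i}\av{W_S}|\le\av{H_1W_S}\ \text{ on }C_S,\qquad
\frac{\sigma|\bar u^\top z|}{\sqrt N}\,|\partial_{z_i}\av{W_T}|\le\av{H_1W_T}\ \text{ on }C_T.
\]
\end{lemma}

\begin{proof}
It suffices to prove the inequalities conditionally on $d$, with $u,v$ in place of $\bar u,\bar v$, and then average over $d$. Note that $\|d\|_\infty\le2$.

Write $(A,B)=(\bar A,\bar B)+\sigma G$. Let $V$ be an affine vector field on the space of pairs $(A,B)$. Let $\dot M$ be the derivative of $M$ along $V$, and put $Z_V\coloneqq G\cdot V-\sigma\dv V$, where the dot is the entrywise inner product. Gaussian integration by parts states that $\sigma\E[\partial_V\Phi]=\E[Z_V\Phi]$. We apply it to $\Phi=W\varphi(q_\xi)$, which has polynomial growth together with its derivatives. This gives
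\begin{equation}\label{eq:ibp}
\av{(\gamma^\top\dot Mz)W}=\av{Z_VW}-\sigma\av{\partial_VW}.
\end{equation}
We use one vector field for each arm.

\medskip\noindent\textbf{The $s$-arm.} Choose a constant field with $\dot M=e_iv^\top-ve_i^\top$. If $i$ indexes a variable $x_i$ in the QP model, the field subtracts $v$ from column $i$ of $A$. In the other cases it adds $v^\top$ to the row of $A$ indexed by $i$. The corresponding variable $Z_1\coloneqq Z_V$ is a centered Gaussian with variance $\|v\|^2\le4N$.

Since $i\notin S$, we have $\partial_VW_S=0$. On $C_S$ we have $z_i=0$, so $\dot Mz=(v^\top z)e_i$. By \eqref{eq:deriv} and \eqref{eq:ibp},
\begin{equation}\label{eq:sarm}
\sigma|v^\top z|\,|\partial_{s_i}\av{W_S}|\le\av{|Z_1|W_S}.
\end{equation}

\noindent\textbf{The $z$-arm.} In the LCP model there is nothing to prove, and we set $Z_2=0$. In the QP model, let $K$ be the data matrix whose columns are indexed by the block of $i$. Thus $K=\left(\begin{smallmatrix}A\\B\end{smallmatrix}\right)$ for the block of $x$, and $K=A^\top$ for the block of $y$. It has $p\le N$ rows. Choose the field $\dot K=K_iu^\top$, which adds multiples of column $i$ to all columns. Then
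\[
\dot M=Me_iu^\top+ue_i^\top M.
\]
This is the derivative at $\alpha=0$ of $R^\top MR$, where $R=I+\alpha e_iu^\top$.

We first check that this congruence changes the weights slowly. Since $i\in T$, we have $(R^\top MR)_{TT}=R_{TT}^\top M_{TT}R_{TT}$. Put $\kappa\coloneqq\det R_{TT}=1+\alpha d_i$. Then $D_T$ becomes $\kappa^2D_T$. Since $R^\top(v+u/\kappa)=d$, the minor $\widehat D_T$ becomes $\kappa^2Q(v+u/\kappa)$, where
\[
Q(h)\coloneqq h_T^\top\adj(M_{TT})h_T\ge0.
\]
Conjugating $M_{TT}$ by the diagonal matrix with entries $+1$ on one block and $-1$ on the other gives $M_{TT}^\top$. The same therefore holds for its adjugate, so $Q$ has no cross terms between the blocks. Hence $\widehat D_T=Q(v)+Q(u)$ becomes $\kappa^2Q(v)+Q(u)$. For both choices of $W$ we conclude that
\[
|\partial_VW_T|\le2|d_i|W_T\le4W_T.
\]

On $C_T$ we have $s_i=0$, that is, $e_i^\top Mz=-(q_i+\lambda d_i)$ for $q=q_\xi$. Therefore
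\[
\dot Mz=(u^\top z)M_i-(q_i+\lambda d_i)u.
\]
Writing $Z_2\coloneqq Z_V$, we obtain from \eqref{eq:deriv} and \eqref{eq:ibp} that
\begin{equation}\label{eq:zarm}
\sigma|u^\top z|\,|\partial_{z_i}\av{W_T}|\le\av{\big(|Z_2|+(|q_i|+8)|\gamma^\top u|+4\big)W_T}.
\end{equation}
To bound $Z_2$, write the columns of $K$ as $K_j=\bar K_j+\sigma G_j$. Since $\dv V=pd_i$,
\[
Z_2=K_i^\top\sum_{j\ne i}u_jG_j+d_i\bar K_i^\top G_i+\sigma d_i\big(\|G_i\|^2-p\big).
\]
The sum over $j\ne i$ is independent of $K_i$, and $\|\bar K_i\|^2\le2$. The three terms thus have second moments at most $\|u\|^2(2+\sigma^2p)$, $8$ and $8\sigma^2p$. As $\sigma^2p\le1$, this gives $\E Z_2^2=O(N)$.

By \eqref{eq:sarm} and \eqref{eq:zarm}, the lemma holds with
\[
H_1\coloneqq N^{-1/2}\big(|Z_1|+|Z_2|+(|q_i|+8)|\gamma^\top u|+4\big).\qedhere
\]
\end{proof}

\subsection{Proof of the Main Theorem}

The last ingredient is a crude bound on the size of the solution at a single value of $\lambda$. It is proved in Appendix~\ref{app:tail}.

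\begin{lemma}[Size of the solution]\label{lem:tail}
Consider a $\sigma$-smoothed instance and a fixed vector $h$ with $\|h\|_\infty\le8$. Let $Y$ be the supremum of $\|z\|_1$ over all solutions of $\mathrm{LCP}(M,q+h)$, with $Y=0$ if there are none. Then $\E(1+Y)^{2\epsilon}=O(1)$ for $\epsilon\coloneqq1/(28\log(e/\sigma))$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $i$. We apply Theorem~\ref{thm:count} with $\Omega=\{0\le\lambda\le4\}$ and $H=H_0+H_1$. By \eqref{eq:moments}, $\E H^2=O(1)$. Define
\[
\chi\coloneqq1+\frac{|\bar d^\top z|}{\sqrt N},\qquad\chi_u\coloneqq1+\frac{|\bar u^\top z|}{\sqrt N},\qquad\chi_v\coloneqq1+\frac{|\bar v^\top z|}{\sqrt N}.
\]
By Lemmas~\ref{lem:vector} and \ref{lem:matrix}, condition (i) holds as long as $\ell\le\sigma\chi_v+\tau\lambda$ on the $s$-arm and $r\le\sigma\chi_u+\tau\lambda$ on the $z$-arm.

\medskip\noindent\textbf{Choice of arms.} Let $\xi\in C_{S,i}\cap\Omega$ and $\chi_0=\chi(\xi)$. At least one of $\chi_u(\xi)$ and $\chi_v(\xi)$ is at least $\chi_0/2$. Take
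\[
(\ell,r)\coloneqq\begin{cases}
(\sigma\chi_0/2+\tau\lambda,\ \ \sigma/2+\tau\lambda)&\text{if }\chi_v(\xi)\ge\chi_0/2,\\
(\sigma+\tau\lambda,\ \ \sigma\chi_0/4+\tau\lambda)&\text{otherwise}.
\end{cases}
\]
The vector $z$ is constant on the $s$-arm, so the condition on $\ell$ holds. In the first case the condition on $r$ holds because $\chi_u\ge1$. In the second case we need $\chi_u\ge\chi_0/4$ along the $z$-arm. If $\tau=0$, this holds because $\chi_u$ changes by at most $r\le\chi_0/4$. If $\tau=1$, it holds because $\chi_u$ can only increase. This verifies (i).

Similarly, $\chi$ changes along the arms by at most $r\le\chi_0/2+4\tau$, and can only increase when $\tau=1$. So it stays in $[\chi_0/2,6\chi_0]$. In both cases $\ell r\ge\sigma(\sigma+\tau\lambda)\chi_0/4$. Hence (ii) holds for
\[
f_1\coloneqq\frac{288\,\chi^{\epsilon}}{\sigma+\tau\lambda},\qquad f_2\coloneqq\frac{1}{\sigma\chi^{1+\epsilon}}\qquad\text{on }\Omega,
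\]
with $f_1=f_2=0$ elsewhere and $\epsilon$ as in Lemma~\ref{lem:tail}.

\medskip\noindent\textbf{The two integrals.} We have $\chi\le1+\|z\|_1$. Apply Lemma~\ref{lem:mono}, then Cauchy--Schwarz, and then Lemma~\ref{lem:tail} with $h=\lambda d$, conditionally on $d$. This gives
\[
\E\Big[H\int_\Gamma f_1|\dd\lambda|\Big]=O\Big(\int_0^4\frac{\dd\lambda}{\sigma+\tau\lambda}\Big)=
\begin{cases}O(1/\sigma)&\text{if }\tau=0,\\O(\log(1/\sigma))&\text{if }\tau=1.\end{cases}
\]
On $\Gamma$ we also have $\chi\ge1+|\nu|/(2\sqrt N)$. By Lemma~\ref{lem:mono}, almost surely
\[
\int_\Gamma f_2\big(|\dd\lambda|+|\dd\nu|\big)\le\frac1\sigma\Big(4+\int_\R\Big(1+\frac{|t|}{2\sqrt N}\Big)^{-1-\epsilon}\dd t\Big)=O\Big(\frac{\sqrt N\log(1/\sigma)}{\sigma}\Big).
\]
Insert these estimates into Theorem~\ref{thm:count} and sum over $i$. The expected number of breakpoints with $\lambda\in[0,4]$ then satisfies the bound in (a) when $\tau=0$, and the bound in (b) when $\tau=1$.

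\medskip\noindent\textbf{From breakpoints to pivots.} Let $d\ge\one$. Every breakpoint has $\lambda\le\|q\|_\infty$. If $z=0$, this follows from $q_i+\lambda d_i=0$. Otherwise it follows from
\[
\lambda\,d^\top z=-z^\top Mz-q^\top z\le\|q\|_\infty\|z\|_1.
\]
The event $\|q\|_\infty>4$ has probability at most $2Ne^{-9N/2}$, and there are at most $N2^N$ breakpoints. So the breakpoints with $\lambda>4$ contribute $O(1)$ to the expectation. By Theorem~\ref{thm:classical}, the number of pivots is at most one plus the number of breakpoints with $\lambda>0$.
\end{proof}

\section{Unperturbed Matrices and the Projections Curve}\label{sec:fixed}

Perturbing $M$ destroys sparsity and combinatorial structure. We can leave $M$ untouched if we allow the bound to depend on the size of the solution.

\begin{theorem}[Noise in $q$ only]\label{thm:fixed}
Let $M$ be any monotone matrix whose columns have norm at most $1$. Let $q=\bar q+\sigma\gamma$, with $\bar q$ and $\sigma>0$ arbitrary, and let $\Lambda,R>0$.
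\begin{enumerate}
\item[(a)] For a fixed direction, the expected number of breakpoints with $\lambda\in[0,\Lambda]$ and $|d^\top z|\le R$ is at most $6N\sigma^{-1}\sqrt{\Lambda(\Lambda+2R+2\sigma)}$.
\item[(b)] For a random covering vector, the expected number of breakpoints with $\lambda\in[0,\Lambda]$ and $\|z\|_1\le R$ is $O\big(N\sqrt{(\Lambda+R+\sigma)/\sigma}\big)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:count} with $H=H_0$ and $\ell=r=\sigma+\tau\lambda$. Condition (i) is Lemma~\ref{lem:vector}. Let $f_1$ and $f_2$ vanish for $\lambda\notin[0,\Lambda]$. For $\lambda\in[0,\Lambda]$, let $f_1=(\sigma+\tau\lambda)^{-2}$. Let $f_2$ be the indicator of $|d^\top z|\le R+\sigma$ in case (a), and of $\|z\|_1\le R+\Lambda+\sigma$ in case (b). Then (ii) holds.

By Lemma~\ref{lem:mono}, the two path integrals in case (a) are at most $\Lambda/\sigma^2$ and $\Lambda+2R+2\sigma$, and here $\E H_0\le3$. In case (b) they are at most $1/\sigma$ and $\Lambda+2(R+\Lambda+\sigma)$, and $\E H_0=O(1)$. Sum over $i$.
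\end{proof}

We now return to the conjecture of \cite{GMP}.

\begin{remark}[The worst case]\label{rem:MY}
For each $p$, Mairal and Yu \cite{MY} construct an invertible $X\in\R^{p\times p}$ and a vector $y$ such that the minimizer $\beta(t)$ of $\frac12\|y-X\beta\|^2+t\|\beta\|_1$ has $(3^p+1)/2$ affine pieces on $t>0$. The polytope $\Poly=\{x:\|X^\top x\|_\infty\le1\}$ contains $0$ and has $2p$ facets. Lasso duality gives $\Pi_\Poly(\lambda y)=\lambda\big(y-X\beta(1/\lambda)\big)$. This projections curve therefore has $(3^p+1)/2$ affine pieces as well.
\end{remark}

The algorithms of \cite{GMP} trace the curve only up to a fixed step size. Over such a range, perturbing the right-hand side of the polytope removes the exponential behavior.

\begin{corollary}[Smoothed projections curve]\label{cor:proj}
Let $\Poly=\{x:Ax\le\bar b+\sigma\gamma\}$, where $A$ is any matrix with $m$ rows of norm at most $1$. Fix $x_0$, a vector $w$ with $\|w\|\le1$, and $\Lambda\ge\sigma$. Let $\beta$ be the number of breakpoints of $g(\lambda)=\Pi_\Poly(x_0-\lambda w)$ in $(0,\Lambda)$ if $x_0\in\Poly$, and let $\beta=0$ otherwise. Then $\E\beta\le14\,m^{5/4}\Lambda/\sigma$.
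\end{corollary}

\begin{proof}
Write $g(\lambda)=x_0-\lambda w-A^\top z/\sqrt m$. The optimality conditions of the projection are \eqref{eq:path} with
\[
M=AA^\top/\sqrt m,\qquad q=\bar b+\sigma\gamma-Ax_0,\qquad d=Aw.
\]
The curve $g$ is affine on each piece of $\Gamma$, so its breakpoints come from breakpoints of $\Gamma$. If $x_0\in\Poly$, then $|d^\top z|\le\sqrt m\,\|x_0-\lambda w-g(\lambda)\|\le\sqrt m\,\Lambda$. Apply Theorem~\ref{thm:fixed}(a) with $R=\sqrt m\,\Lambda$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

\begin{theorem}[The exponents of $\sigma$ are optimal]\label{thm:lower}
For every sufficiently small $\sigma$, there are $\sigma$-smoothed linear programs with $N=O(\log(1/\sigma))$ on which the expected number of pivots of \textsc{Lemke} is at least
\begin{enumerate}
\item[(a)] $\sigma^{-1}/\log^{O(1)}(1/\sigma)$, for $d=\one$;
\item[(b)] $\sigma^{-1/2}/\log^{O(1)}(1/\sigma)$, for every $d\in[1,2]^N$, with the program independent of $d$.
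\end{enumerate}
\end{theorem}

\begin{proof}
Let $L$ be a large integer, and let $a$ range over the $2^L$ odd multiples of $2^{-L-1}$ in $(0,1)$. Consider the program
\begin{equation}\label{eq:fold}
\min\ -5x_0+\sum_{j=1}^L2^{-j}x_j\quad\text{s.t.}\quad-x_0\ge-a,\quad x_j\ge\pm(x_{j-1}-2^{-j})\ \ (j\in[L]),\quad x\ge0.
\end{equation}
Set $x_0=a$ and $x_j=|x_{j-1}-2^{-j}|$, and let $\eta_j$ be the sign of $x_{j-1}-2^{-j}$. Each $x_j$ is an odd multiple of $2^{-L-1}$ in $(0,2^{-j})$. The first row and one row of each pair are tight. The other row of pair $j$ has slack $2x_j$. The multipliers of the tight rows are
\[
y_L=2^{-L},\qquad y_j=2^{-j}+\eta_{j+1}y_{j+1}\quad(1\le j<L),\qquad y_0=5-\eta_1y_1.
\]
By downward induction, $2^{-L}\le y_j\le2^{1-j}-2^{-L}$ for $j\ge1$. We have thus found an optimal basis whose primal and dual basic variables all lie in $[2^{-L-1},6]$. Since $x_L=2^{-L-1}$ and $x_{j-1}=2^{-j}+\eta_jx_j$, the signs determine $a$. The $2^L$ bases are therefore distinct.

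The tight rows form a triangular matrix whose inverse has entries of size $L^{O(1)}$. Hence there is an absolute constant $C$ with the following property: if every entry of the data changes by at most $\delta\coloneqq2^{-L}L^{-C}$, then the basis stays nonsingular and all basic variables stay positive.

Level $\lambda$ of Lemke's path solves the program in which $\lambda d$ has been added to the costs and to the left-hand sides of the rows. We arrange for $\lambda$ to play the role of $a$.

\medskip\noindent\textbf{Case (a).} Start from \eqref{eq:fold} with $a=0$. Subtract $x_0$ from the left-hand side of each of the $2L$ paired rows. Add a variable $x_{L+1}$ of cost $0$ and the row $x_1+\dots+x_{L+1}\ge3$.

At level $\lambda=a$ we take $x_0=a$, which cancels $\lambda$ in the paired rows. The new row is tight with $x_{L+1}\ge1$. Its multiplier is $a$, which cancels $\lambda$ in the costs of $x_1,\dots,x_L$. So $x_j$ and $y_j$ are as above for $j\in[L]$, and
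\[
y_0=5-a-\eta_1y_1-\sum_{j=1}^Ly_j\ge1.
\]
The tight rows are again triangular, with inverse entries $L^{O(1)}$. After increasing $C$ if necessary, all $2^L$ bases survive noise of size $\delta$ in each entry.

\medskip\noindent\textbf{Case (b).} Replace the first row of \eqref{eq:fold} by $-(\delta/4)x_0\ge0$, and let $d_0$ be the entry of $d$ for this row. Consider the level $\lambda=\delta a/(4d_0)$, and divide the row by $\delta/4$, which does not affect the optimal basis. We recover \eqref{eq:fold}, with the costs and the other right-hand sides changed by at most $\delta/2$. All $2^L$ bases therefore survive noise of size $\delta^2/8$ in each entry.

\medskip
Finally, divide all data by $10L$ to meet the normalization. This only rescales $\lambda$ and $s$. With probability at least $1/2$, all $O(L^2)$ noise entries are at most $L\sigma$ in absolute value. Choose $L$ as large as possible subject to $10L^2\sigma\le\delta$ in case (a), or $10L^2\sigma\le\delta^2/8$ in case (b).

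On this event, the solution found above is isolated at each of the $2^L$ levels, and so it is unique by Lemma~\ref{lem:mono}. Running \textsc{Lemke} on $(M,q+\lambda d)$ follows the same path as on $(M,q)$, stopped at level $\lambda$. By Theorem~\ref{thm:classical}, the algorithm thus passes through all $2^L$ solutions. They lie on distinct pieces, so it makes at least $2^L-1$ pivots. The choice of $L$ gives the stated bounds.
\end{proof}

\section{Conclusion}

Monotone complementarity paths can be exponentially long, but a small perturbation makes them short. Lemke's algorithm, and with it the self-dual simplex method, has polynomial smoothed complexity, and we have determined the exponent of the noise level for both the textbook and a random covering vector. The proof replaces the planar geometry of shadows by a $2\times2$ inequality for monotone matrices, which is why linear and quadratic objectives can be treated together.

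Two questions are left open. We have not shown that the exponent $5/4$ is optimal. Also, our bounds are polynomial in the number of constraints, while the shadow-vertex bounds for linear programs are polylogarithmic in it. It would be interesting to obtain such a dependence for quadratic programs.

\appendix
\section{Size of the Solution}\label{app:tail}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Absorb $h$ into $q$. The estimates \eqref{eq:moments} remain valid. We will show that
\begin{equation}\label{eq:tail}
\Pr\big[Y>6N^2t^{-7}\big]=O\big(N^{3/2}t/\sigma\big)\qquad\text{for all }t\in(0,1].
\end{equation}
Since $N\le\sigma^{-2}$, integrating \eqref{eq:tail} gives $\E(1+Y)^{1/14}\le(e/\sigma)^{O(1)}$. Jensen's inequality with exponent $28\epsilon=1/\log(e/\sigma)\le1$ then proves the lemma.

By Markov's inequality, outside an event of probability $O(t)$ we have $\|B\|\le1/t$ and $\|q\|_\infty\le1/t$. Assume this from now on.

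\medskip\noindent\textbf{LCP model.} Outside an event of probability at most $Nt/\sigma$, each column of $B$ is at distance at least $t$ from the span of the others. Then $\|Bz\|\ge t\|z\|_\infty\ge t\|z\|_1/N$ for all $z$. A solution satisfies $\|Bz\|^2=-q^\top z\le\|z\|_1/t$. Hence $\|z\|_1\le N^2t^{-3}$.

\medskip\noindent\textbf{QP model.} Consider the two systems $Xw\ge a$, $w\in\mathcal K$, given by
\[
(X,a,\mathcal K)=(A,\ b,\ \R^n_+)\qquad\text{and}\qquad(X,a,\mathcal K)=\big([B^\top,-A^\top],\ -c,\ \R^k\times\R^m_+\big).
\]
If $(x,y)$ solves the LCP, then $x$ is feasible for the first system and $(Bx,y)$ for the second. We claim that, outside an event of probability $O(N^{3/2}t/\sigma)$, each system that is feasible has a point $w^\circ\in\mathcal K$ with
\begin{equation}\label{eq:witness}
Xw^\circ\ge a+t\one,\qquad\|w^\circ\|_\infty\le2/t^2.
\end{equation}

Let $\mu\coloneqq\max\{\min_j(Xw)_j:\ w\in\mathcal K,\ \|w\|_\infty=1\}$. This is the largest of at most $2N$ quantities, each obtained by fixing one coordinate $w_l$ to $+1$ or $-1$. Adding $\alpha\one$ to column $l$ of $X$ shifts such a quantity by exactly $\pm\alpha$. The coefficient of $\one$ in that column is Gaussian with standard deviation at least $\sigma/\sqrt N$, and is independent of the rest of $X$. Therefore $\Pr[|\mu|\le t]=O(N^{3/2}t/\sigma)$.

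Similarly, condition on $X$ and on the component of $a$ orthogonal to $\one$. Feasibility is monotone in the remaining component. So the probability that the system is feasible for $a$ but not for $a+t\one$ is $O(\sqrt N\,t/\sigma)$.

Exclude these events. If $\mu>t$, then $2/t^2$ times a maximizer in the definition of $\mu$ satisfies \eqref{eq:witness}. If $\mu<-t$, take any $w^\circ$ that is feasible for $a+t\one$. It satisfies $-1/t\le\min_j(Xw^\circ)_j\le-t\|w^\circ\|_\infty$, so \eqref{eq:witness} holds again. This proves the claim.

Let $z=(x,y)$ be a solution, with slack $s$. Let $x^\circ$ and $(p^\circ,y^\circ)$ be the points given by the claim, and put $z^\circ=(x^\circ,y^\circ)$. Using $s^\top z^\circ\ge0$ and $s^\top z=0$, we get
\begin{align*}
t\|z\|_1&\le x^\top(B^\top p^\circ-A^\top y^\circ+c)+y^\top(Ax^\circ-b)+s^\top z^\circ-s^\top z\\
&=(Bx)^\top(p^\circ+Bx^\circ)-\|Bx\|^2+q^\top z^\circ\\
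&\le\tfrac14\|p^\circ+Bx^\circ\|^2+q^\top z^\circ\ \le\ 4Nt^{-6}+2Nt^{-3}.
\end{align*}
Thus $\|z\|_1\le6Nt^{-7}$, which proves \eqref{eq:tail}.
\end{proof}

\end{document}
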